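\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The equation $x^p+y^p=z^r$ for infinitely many signatures]{Resolution of the equation $x^p+y^p=z^r$ for infinitely many prime signatures using Frey abelian varieties}
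\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fermat equations, Frey abelian varieties, power residues, isogenies}
\subjclass[2020]{Primary 11D41}

\begin{abstract}
We prove that $x^p+y^p=z^r$ has no solution in non-zero coprime integers for almost all pairs of primes $(p,r)$ with $r\le p^\kappa$, where $\kappa>0$ is an absolute constant. No congruence condition is imposed on the solutions. For fixed $r\ge5$ and large~$p$, we show that a solution forces the class group of $\Q(\zeta_p)$ to have $r$-rank larger than $p^{1/125}$. The proof combines a criterion for power non-residues on small multiplicative subgroups with an isogeny criterion for superelliptic Frey varieties. It uses the recently established Riemann hypothesis for Dedekind zeta functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ and $r$ be prime numbers. A solution $(a,b,c)\in\Z^3$ of the generalized Fermat equation
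\begin{equation}\label{eppr}
x^p+y^p=z^r
\end{equation}
is \emph{non-trivial} if $abc\ne0$ and \emph{proper} if $\gcd(a,b,c)=1$. For $p\ge5$ there are finitely many proper solutions by Darmon--Granville \cite{DG}, and all of them are expected to be trivial. This is known for $r=p$ by Wiles, and for $r=2,3$ by Darmon--Merel \cite{DM} and Poonen. For $r\ge5$, Darmon \cite{darmon} proposed a program in which Frey curves are replaced by abelian varieties of higher dimension.

The main obstacle in that program comes from the trivial solutions. To tell them apart from a putative non-trivial one, Darmon appeals to a conjecture on large Galois images, which remains open (see also \cite{CPV}). The results obtained without it impose congruence conditions that no trivial solution satisfies. Thus Billerey, Chen, Dieulefait and Freitas \cite{BCDF} exclude the solutions with $r\mid ab$ and $2\nmid ab$ when $r$ is regular and $p$ is large. Later results of this kind include \cite{CK} for $r=5$, and \cite{BCDF2} for the signature $(r,r,p)$.

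For distinct primes $p,r\ge5$, equation \eqref{eppr} has been solved completely for $(p,r)=(5,7)$, $(5,19)$, $(7,5)$ by Dahmen--Siksek \cite{DS} and for $(13,5)$ by Best--Dahmen--Freitas \cite{BDF}. These papers treat a few more pairs using the generalized Riemann hypothesis. Mih\u{a}ilescu \cite{Mih} obtained restrictions on the solutions under class number hypotheses. The survey \cite{RG} also reports an unrefereed claim of Bartolom\'e and Mih\u{a}ilescu for $r>3\sqrt{p\log_2p}$, a range disjoint from ours. Apart from that claim, only finitely many such pairs appear to have been settled.

Our aim is to solve \eqref{eppr} completely for almost all signatures in an unbounded region. Throughout, we put $\kappa=2^{-21}$. We have not tried to optimize this value.

\begin{theorem}\label{T:almost}
There is a set $\calP$ of prime numbers, of relative density one, with the following property. For $p\in\calP$, equation \eqref{eppr} has no non-trivial proper solution for any prime $r\le p^\kappa$, with at most $p^{\kappa/2+o(1)}$ exceptional $r$ as $p\to\infty$.
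\end{theorem}

In particular, the generalized Fermat conjecture holds for a sequence of prime signatures $(p,p,r)$ with $p\neq r$ in which both $p$ and $r$ tend to infinity.

Theorem~\ref{T:almost} follows from a result on individual signatures. For $r$ odd, let $t_r(p)$ be the dimension over $\F_r$ of the subgroup of $\Cl(\Q(\zeta_p))[r]$ on which complex conjugation acts by~$-1$. Then $r^{t_r(p)}$ divides the relative class number $h_p^-$.

\begin{theorem}\label{T:rank}
There is an absolute constant $C$ such that the following holds. Let $p>C$ and $5\le r\le p^\kappa$ be primes, and suppose that $t_r(p)\le p^{1/125}$. Then equation \eqref{eppr} has no non-trivial proper solution. This applies in particular when $r\nmid h_p^-$.
\end{theorem}

For fixed $r$ one expects $t_r(p)=p^{o(1)}$, and Theorem~\ref{T:rank} would then solve \eqref{eppr} for all large~$p$. We do not prove this bound, so the asymptotic problem for a fixed $r\ge5$ is reduced here to a question on class groups, but is not settled.

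The proof has two parts. The hypothesis on $t_r(p)$ produces a rational function of small degree whose values at the primitive $p$-th roots of unity are $r$-th powers. Reducing modulo primes $\ell\equiv1\pmod{pr}$ of size $p^{9/4}$, we show with the criterion of Section~\ref{S:local} that all of them divide $ab(a^2-b^2)$. These primes are large enough to detect isogenies over $\Q(\zeta_{pr})$. By the criterion of Section~\ref{S:global}, a Frey abelian variety attached to $(a,b)$ is then isogenous to one attached to a zero of $xy(x^2-y^2)$. This makes $a$ and $b$ too small for $ab(a^2-b^2)$ to have so many prime factors. Modularity is not used.

We rely on the Riemann hypothesis for Dedekind zeta functions. It was proved very recently in \cite{ERH} (see also \cite{ERH2}), following the case of Dirichlet $L$-functions (see \cite{Banks}). These works are at present preprints. They enter only through the estimate \eqref{E:cheb} below, and a reader who prefers may regard Theorems~\ref{T:almost}, \ref{T:rank} and~\ref{T:isog} as conditional on that estimate.

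All constants implied by $O$, $\ll$ and $\gg$ are absolute, and ``$p$ large'' means that $p$ exceeds an absolute constant.

\section{A non-residue criterion}\label{S:local}

We will work modulo the following primes.

\begin{definition}
A prime number $\ell$ is \emph{auxiliary} for $(p,r)$ if $\ell\equiv1\pmod{pr}$ and $\frac12p^{9/4}<\ell\le p^{9/4}$.
\end{definition}

In this section $\ell$ is an auxiliary prime, $N=(\ell-1)/r$ and $k=\overline{\F}_\ell$. We write $\mu_p\subset\F_\ell^\times$ for the group of $p$-th roots of unity. We show that the $r$-th power residue symbol of a polynomial with few roots cannot be nearly constant on $\mu_p$.

Since $\mu_p$ has about $\ell^{4/9}$ elements, Weil's bound gives no information, and neither does the form of Stepanov's method due to Hanson--Petridis \cite{HP}. Recently Cochrane \cite{Coc} broke the square-root barrier for bilinear character sums, and bounded the cliques of the Paley graph by $O(\ell^{2/5})$. We take from that work the idea of using two variables ranging over a grid, and the natural limit of our argument is the same exponent $2/5$. Starting from an auxiliary expression that vanishes identically, and then counting orders of contact, are ideas found in \cite{CCS} and \cite{Lew}. We need a statement for polynomials with a growing number of roots, and we give a complete proof.

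\begin{theorem}\label{T:local}
Let $p$ be large, $\varepsilon=1/40$ and $r\le p^\varepsilon$. Let $F\in k[z]$ be a non-constant polynomial such that
\begin{enumerate}[(i)]
\item $F(0)\ne0$,
\item $F$ has at most $p^\varepsilon$ distinct roots,
\item every root of $F$ has multiplicity less than $r$.
\end{enumerate}
Then for every $u\in k^\times$ there are more than $p^\varepsilon$ elements $\zeta\in\mu_p$ with $F(\zeta)^N\ne u$.
\end{theorem}

We begin with a zero estimate.

\begin{lemma}\label{L:wronski}
Let $f_1,\dots,f_D\in k[y]$ be non-zero and pairwise non-proportional. Suppose that their product has at most $s$ distinct roots, and that each root of each $f_i$ has multiplicity less than $r$. Let $V_1,\dots,V_D$ be spaces of polynomials of degree at most $\delta$, of total dimension at most $\rho$, where $\rho\ge1$. Assume that
\[
T:=\rho\delta+\rho^2s+\rho<N,
\]
and let $m\ge2\rho$. Then there are at most $2T/m$ points $\beta\in k$, not roots of any $f_i$, for which some non-zero tuple $(g_i)\in\prod V_i$ makes $\sum g_if_i^N$ vanish to order at least $m$ at $\beta$.
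\end{lemma}

\begin{proof}
We may discard the indices with $V_i=0$. Let $W$ be the Wronskian of the polynomials $gf_i^N$, where $g$ runs through a basis of $V_i$ and $1\le i\le D$. Let $\Lambda$ be the squarefree monic polynomial with the same roots as $\prod f_i$. By induction, the $j$-th derivative of $gf_i^N$ is $f_i^N\Lambda^{-j}$ times a polynomial of degree at most $\delta+js$. So if $W\ne0$, it has at most $T-\rho$ zeros away from the roots of $\Lambda$, counted with multiplicity.

If a non-trivial combination $\sum g_if_i^N$ vanishes to order $o$ at $\beta$, then $W$ vanishes there to order at least $o-\rho$. When $W\neq0$ this proves the lemma, and it also shows that
\begin{equation}\label{E:order}
o\le T\qquad\text{if }\Lambda(\beta)\ne0.
\end{equation}

We prove that $W\ne0$ by induction on $D$. Polynomials whose orders at some point are distinct elements of $[0,\ell-1]$ have non-zero Wronskian, because its lowest coefficient is a non-zero multiple of the Vandermonde determinant of these orders. If $D=1$, we factor out $f_1^N$ and apply this to a suitable basis of $V_1$, as $\delta<\ell$.

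If $D>1$, choose $\sigma\in k$ at which the $f_i$ do not all have the same order. For each $e$, apply the induction hypothesis to the polynomials $f_i/(y-\sigma)^e$, where $f_i$ runs through those of order exactly $e$ at $\sigma$. It shows that the corresponding $gf_i^N$ are linearly independent. By \eqref{E:order}, their span has a basis whose orders at $\sigma$ are distinct and lie in $[eN,eN+T]$. Since $T<N$ and $e<r$, these intervals are disjoint and contained in $[0,\ell-1]$. Hence $W\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Suppose that $F(\zeta)^N=u$ for all but at most $p^\varepsilon$ elements of $\mu_p$. Changing $u$, we may take $F$ monic, say
\[
F(z)=\prod_{i=1}^D(z-\gamma_i)^{e_i},\qquad 0<e_i<r,\qquad E:=\deg F\le p^{2\varepsilon},
\]
with distinct $\gamma_i\in k^\times$. The $\theta\in k^\times$ for which $F(\theta z)$ is proportional to $F(z)$ act freely on the roots, so they form a group of order $g\le D<p$. As $F(0)\ne0$, we have $F(z)=F_1(z^g)$. The map $z\mapsto z^g$ permutes $\mu_p$, so we may replace $F$ by $F_1$. Thus we may assume that
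\begin{equation}\label{E:norot}
F(\theta z)\text{ is proportional to }F(z)\text{ only for }\theta=1.
\end{equation}

Put $n=2\lfloor p^{1-\varepsilon}/8\rfloor$ and fix a generator $\zeta$ of $\mu_p$. There are $2n$ consecutive powers $\zeta^{j_0+1},\dots,\zeta^{j_0+2n}$ at which $F^N=u$. Define
\[
\calA=\{\zeta^{j_0+j}:1\le j\le n\},\qquad \calB=\{\zeta^{-j}:0\le j<n\},\qquad f(x,z)=\prod_{i=1}^D(z-\gamma_ix)^{e_i}.
\]
For $\alpha\in\calA$ and $\beta\in\calB$ we have
\begin{equation}\label{E:grid}
f(\beta,\alpha)^N=\beta^{EN}u,
\end{equation}
which is non-zero and independent of $\alpha$. We set $M_i=e_iN$ and
\[
m=\Big\lfloor\frac n{16D}\Big\rfloor,\qquad q=\Big\lceil\frac{8E(N+n)}n\Big\rceil,\qquad d=2E(n+q),\qquad J=\Big\lfloor\frac dn\Big\rfloor+1.
\]
The sizes of these parameters are
\begin{equation}\label{E:sizes}
N\gg p^{9/4-\varepsilon},\quad n\gg p^{1-\varepsilon},\quad m\gg p^{1-2\varepsilon},\quad d\ll p^{5/4+5\varepsilon},\quad J\ll p^{1/4+6\varepsilon}.
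\end{equation}

\medskip\noindent\emph{Step 1: an identity of small degree.}
Write $h(z)=f(x,z)f(y,z)$. We construct a non-zero vector $(P_\alpha)_{\alpha\in\calA}$ of polynomials in $k[x,y]$, of degree at most $d$ in each variable, such that
\begin{gather}
h(\alpha)^n\mid P_\alpha,\qquad \sum_\alpha P_\alpha\, h(\alpha)^N=0,\label{E:syz}\\
\sum_\alpha P_\alpha\,(\alpha-\gamma_iy)^{-j}=0\qquad(1\le i\le D,\ 0\le j\le m).\label{E:orth}
\end{gather}

We use residues, as in Hermite's construction of Pad\'e approximants. Split $\calA$ into two halves $\calA_0$ and $\calA_1$. For $\alpha_0\in\calA_0$ consider
\[
\frac{h(z)^{N+n+q}}{(z-\alpha_0)\prod_{\alpha\in\calA_1}(z-\alpha)^{q+1}}.
\]
Since $n\ge8E$, we have $nq/2\ge2E(N+n+q)$. So this function of $z$ vanishes to order at least $2$ at infinity, and its residues at the points of $\calA$ add up to zero. The residue at $\alpha$ is a $k$-linear combination of the Taylor coefficients of order at most $q$ of the numerator. It is therefore divisible by $h(\alpha)^{N+n}$, and has degree at most $E(N+n+q)$ in $x$ and in $y$. Dividing it by $h(\alpha)^N$, we obtain a solution of \eqref{E:syz} of degree at most $d/2$ in each variable.

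Among the entries of this solution indexed by $\calA_0$, exactly the one at $\alpha_0$ is non-zero. These $n/2$ solutions are thus independent over $k[x,y]$. Their combinations with coefficients of degree at most $d/2$ in each variable form a $k$-space of dimension $\frac n2(\frac d2+1)^2$. On this space the sums in \eqref{E:orth} are polynomials of degree at most $d$ in each variable, since $m\le n$. So \eqref{E:orth} amounts to at most $(Dm+1)(d+1)^2$ linear conditions. As $Dm+1\le n/8$, there is a non-zero solution.

\medskip\noindent\emph{Step 2: choice of a point of $\calB$.}
Let
\[
\Omega(z)=\sum_{\alpha\in\calA}\frac{P_\alpha}{z-\alpha}.
\]
This is a non-zero rational function of $z$ whose numerator has degree less than $n$. Its expansion at $z=\gamma_ix$ is
\[
\Omega=\sum_{j\ge0}\omega_{i,j}\,(z-\gamma_ix)^j,\qquad \omega_{i,j}=-\sum_\alpha P_\alpha\,(\alpha-\gamma_ix)^{-j-1}.
\]
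Let $\mu$ be the least $j$ for which some $\omega_{i,j}$ is non-zero. Then $\mu<n$, so by \eqref{E:syz} the $\omega_{i,\mu}$ are polynomials, of degree at most $d<nJ$ in $x$. Hence there is $\beta\in\calB$ such that some $\omega_{i,\mu}$ is not divisible by $(x-\beta)^J$. We fix this $\beta$.

Put $\xi=x-\beta$. Near $z=\gamma_i\beta$ we use the coordinate $w=z-\gamma_i\beta$, so that $z-\gamma_ix=w-\gamma_i\xi$. By \eqref{E:grid} we have $\gamma_i\beta\notin\calA$. Thus $\Omega$ has an expansion $\Omega_i\in k[y][[\xi,w]]$, whose coefficients have degree at most $d$ in $y$. Let $\nu$ be the least total degree in $(\xi,w)$ of a term occurring in one of the $\Omega_i$. By the choice of $\beta$ we have $\mu\le\nu<\mu+J$. The part of degree $\nu$ of $\Omega_i$ has the form
\begin{equation}\label{E:lead}
\sum_{j=\mu}^\nu c_{i,j}(y)\,\xi^{\nu-j}(w-\gamma_i\xi)^j,
\end{equation}
and the $c_{i,j}$ are not all zero. We will show that they all vanish.

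\medskip\noindent\emph{Step 3: contact at the other points of $\calB$.}
Let $\Lambda(y)=\prod_{i,j}(\gamma_i\beta-\gamma_jy)$, a polynomial of degree $D^2$. Take $\beta'\in\calB$ with $\Lambda(\beta')\ne0$, and consider
\[
\Phi(z)=\Omega(z)\left(\frac{f(x,z)f(y,z)}{f(\beta,z)f(\beta',z)}\right)^N.
\]
Its poles lie in $\calA$ and at the $2D$ distinct points $\gamma_i\beta$ and $\gamma_i\beta'$. All its residues belong to $k[x,y]$. It vanishes to order at least $2$ at infinity, by \eqref{E:orth} with $j=0$. Its residues at the points of $\calA$ add up to zero, by \eqref{E:syz} and \eqref{E:grid}. This is where we use that $F^N$ is constant.

At $z=\gamma_i\beta'$, put $\eta=y-\beta'$ and $w'=z-\gamma_i\beta'$, and work in $k[x][[\eta,w']]$. By \eqref{E:orth}, the expansion of $\Omega$ is divisible by $(z-\gamma_iy)^m=(w'-\gamma_i\eta)^m$. Hence $w'^{M_i}\Phi$ lies in the ideal $(\eta,w')^{M_i+m}$. The residue of $\Phi$ is the coefficient of $w'^{M_i-1}$ in this series, so it is divisible by $\eta^m$. The residue theorem now gives
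\begin{equation}\label{E:contact}
\sum_{i=1}^D\Res_{z=\gamma_i\beta}\Phi\equiv0\pmod{(y-\beta')^m}.
\end{equation}

\medskip\noindent\emph{Step 4: application of the zero estimate.}
Let $Y$ be a new indeterminate and put $f_i(y)=f(y,\gamma_i\beta)=y^EF(\gamma_i\beta/y)$. By \eqref{E:norot}, the $f_i$ are pairwise non-proportional. Their roots are roots of $\Lambda$ and have multiplicity less than $r$. Near $z=\gamma_i\beta$ we have
\[
\left(\frac{f(x,z)f(y,z)}{f(\beta,z)f(Y,z)}\right)^N=\Big(1-\frac{\gamma_i\xi}w\Big)^{M_i}\,\frac{f_i(y)^N}{f_i(Y)^N}\,H_i,
\]
where
\[
H_i=H_i^0\prod_{j=1}^D\Big(1+\frac w{\gamma_i\beta-\gamma_jy}\Big)^{M_j}\Big(1+\frac w{\gamma_i\beta-\gamma_jY}\Big)^{-M_j}
\]
and $H_i^0\in k[[\xi,w]]$ has constant term $1$. For $0\le\tau<J$, let $G_{i,\tau}(y,Y)$ be the coefficient of $\xi^{\nu+\tau+1}w^{-1}$ in
\[
\Omega_i\,H_i\,(1-\gamma_i\xi/w)^{M_i}.
\]
The last factor is homogeneous of degree zero in $(\xi,w)$, so only the terms of $H_i$ of degree at most $\tau$ contribute. Therefore $\Lambda(y)^\tau\Lambda(Y)^\tau G_{i,\tau}$ is a polynomial, of degree at most $d+JD^2$ in $y$ and at most $JD^2$ in $Y$. Taking the coefficient of $\xi^{\nu+\tau+1}$ in \eqref{E:contact}, we find that
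\[
\sum_{i=1}^D f_i(\beta')^{-N}\,\Lambda(y)^\tau G_{i,\tau}(y,\beta')\,f_i(y)^N
\]
vanishes to order at least $m$ at $y=\beta'$.

Fix $\tau$, and let $V_i\subset k[y]$ be spanned by the coefficients of the powers of $Y$ in $\Lambda(y)^\tau\Lambda(Y)^\tau G_{i,\tau}$. We apply Lemma~\ref{L:wronski} with
\[
s=D^2,\qquad \delta=d+JD^2,\qquad \rho=D(JD^2+1).
\]
By \eqref{E:sizes} we have $\rho\ll p^{1/4+9\varepsilon}$ and $T\ll p^{3/2+14\varepsilon}$, so $T<N$ and $m\ge2\rho$. Suppose that the $G_{i,\tau}$, $1\le i\le D$, are not all zero. Then at most $JD^2$ of our points $\beta'$ make all the $G_{i,\tau}(y,\beta')$ vanish identically, and the lemma gives
\[
n\le D^2+JD^2+2T/m\ll p^{1/2+16\varepsilon}=p^{9/10}.
\]
This contradicts $n\gg p^{39/40}$. Hence $G_{i,\tau}=0$ for all $i$ and all $\tau<J$.

\medskip\noindent\emph{Step 5: conclusion.}
Of the forms $\gamma_i\beta-\gamma_jY$ occurring in $H_i$, only the one with $j=i$ vanishes at $Y=\beta$. So the coefficient of $(\gamma_i\beta-\gamma_iY)^{-\tau}$ in the Laurent expansion of $G_{i,\tau}$ at $Y=\beta$ comes only from \eqref{E:lead} and from the term $\binom{-M_i}\tau w^\tau(\gamma_i\beta-\gamma_iY)^{-\tau}$ of $H_i$. Its vanishing reads
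\[
\binom{-M_i}\tau\sum_{j=\mu}^\nu c_{i,j}\,(-\gamma_i)^{j+\tau+1}\frac{(M_i+j)!}{(M_i-\tau-1)!\,(j+\tau+1)!}=0.
\]
We have $N\le M_i\le\ell-1-N$ and $n+2J<N$. Thus the binomial coefficient and all the factorials are non-zero in $k$. Setting $c'_{i,j}=c_{i,j}(-\gamma_i)^j(M_i+j)!$, we get
\[
\sum_{j=\mu}^\nu\frac{c'_{i,j}}{(j+\tau+1)!}=0\qquad(0\le\tau\le\nu-\mu).
\]
Multiply column $j$ of this square system by $(j+\nu-\mu+1)!$. Row $\tau$ then consists of the values at $j=\mu,\dots,\nu$ of a monic polynomial of degree $\nu-\mu-\tau$. Up to sign, the determinant becomes the Vandermonde determinant of $\mu,\dots,\nu$, which is non-zero in $k$. So all the $c_{i,j}$ vanish, contradicting Step~2.
\end{proof}

\section{An isogeny criterion}\label{S:global}

Let $r\ge5$ be a prime.

\begin{definition}
For $\lambda\in\Qbar\setminus\{0,1\}$, let $C_\lambda$ be the smooth projective curve with affine equation
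\[
y^r=x(x-1)(x-\lambda),
\]
and let $J_\lambda$ be its Jacobian.
\end{definition}

This is a superelliptic analogue of the Frey curve, and is hypergeometric like the varieties of \cite{darmon}. It has genus $r-1$. Over a number field $L$ containing $\lambda$ and $\zeta_r$, the automorphism $y\mapsto\zeta_ry$ makes the Tate module $T_r(J_\lambda)$ free of rank $2$ over $\calO=\Z_r[\zeta_r]$. We obtain a representation
\[
\rho_\lambda\colon G_L\longrightarrow\operatorname{GL}_2(\calO).
\]
We write $h$ for the absolute logarithmic Weil height and $h_F$ for the stable Faltings height.

In this section we show that congruences at the auxiliary primes restrict the isogeny class of $J_\lambda$, and so bound $h(\lambda)$. The comparison of traces is a variant of Faltings' argument \cite[proof of Satz~5]{Fal}. Hypergeometric abelian varieties and isogeny estimates were used to bound heights of points on curves by Alp\"oge \cite{Alp}. What matters here is that all the bounds depend polynomially on $r$.

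We use the following consequence of the Riemann hypothesis for Dedekind zeta functions, due to Lagarias--Odlyzko and Serre \cite[Th\'eor\`eme~4]{Ser}. Let $L'/L$ be a Galois extension of number fields with group $G$, and let $\calC\subset G$ be a conjugacy class. Let $\pi_\calC(X)$ count the primes of $L$ of norm at most $X$ that are unramified in $L'$ and have Frobenius class $\calC$. Then, for $X\ge2$,
\begin{equation}\label{E:cheb}
\pi_\calC(X)=\frac{|\calC|}{|G|}\Big(\Li(X)+O\big(X^{1/2}(\log|d_{L'}|+[L':\Q]\log X)\big)\Big),
\end{equation}
where $d_{L'}$ is the discriminant of $L'$.

\begin{theorem}\label{T:isog}
Let $p$ be large, $5\le r\le p^\kappa$ and $L=\Q(\zeta_{pr})$. Let $\lambda,\lambda_1,\dots,\lambda_4\in L\setminus\{0,1\}$ satisfy the following conditions:
\begin{enumerate}[(i)]
\item $v(\lambda)\equiv v(1-\lambda)\equiv0\pmod r$ for every finite place $v\nmid pr$ of $L$,
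\item $v(\lambda_i)=v(1-\lambda_i)=0$ for every such $v$ and every $i$,
\item for every prime $\fl$ of $L$ above an auxiliary prime, there is an $i$ with $\lambda\equiv\lambda_i\pmod\fl$.
\end{enumerate}
Then $J_\lambda$ is isogenous over $\Qbar$ to one of the $J_{\lambda_i}$, and
\[
h(\lambda)\ll r^6\big(\log p+\max_ih(\lambda_i)\big).
\]
\end{theorem}

The proof needs two lemmas.

\begin{lemma}\label{L:good}
Let $v\nmid r$ be a finite place of a number field containing $\lambda$. If $v(\lambda)$ and $v(1-\lambda)$ are divisible by $r$, then $J_\lambda$ has good reduction at $v$.
\end{lemma}

\begin{proof}
If both valuations are zero, then $C_\lambda$ has good reduction. Otherwise, we substitute $1-x$ or $\lambda x$ for $x$ if necessary, and rescale $y$. The equation becomes $y^r=ux(x-1)(x-\lambda')$, with $u$ a unit and $v(\lambda')$ a positive multiple of $r$. It reduces to $y^r=\bar ux^2(x-1)$. After putting $x=\lambda'x'$ and rescaling $y$ again, it reduces to $y^r=\bar u'x'(x'-1)$ with $\bar u'\ne0$.

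Both reductions have geometric genus $(r-1)/2$, and they are birational to distinct components of the special fibre of a suitable regular model. Since $C_\lambda$ has a rational point, the abelian rank of the special fibre of the N\'eron model is at least the sum of these genera \cite[\S9.2 and \S9.5, Theorem~4]{BLR}. That sum is $r-1=\dim J_\lambda$.
\end{proof}

\begin{lemma}\label{L:height}
For every $\lambda\in\Qbar\setminus\{0,1\}$ we have
\[
\tfrac15h(\lambda)-O(r\log r)\le h_F(J_\lambda)\le2r\,h(\lambda)+O(r\log r).
\]
\end{lemma}

\begin{proof}
Write $f(x)=x(x-1)(x-\lambda)$, and put $\theta=j/r$ for an integer $j$. A basis of the regular differentials on $C_\lambda$ is given by
\begin{equation}\label{E:basis}
dx/y^j\quad(1/3<\theta<1),\qquad x\,dx/y^j\quad(2/3<\theta<1).
\end{equation}
Let $\omega$ be their exterior product. We work over a number field $K$ containing $\lambda$ and $\zeta_r$ over which $C_\lambda$ is semistable. For a place $v$, let $|\cdot|$ extend the usual absolute value on $\Q_v$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. At an infinite place we give the differentials the $L^2$-norm. At a finite place we use the norm whose unit ball is the lattice of N\'eron differentials. This is also the lattice of sections of the dualizing sheaf of a semistable model, and it commutes with finite base change. Then
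\[
h_F(J_\lambda)=-\sum_vn_v\log\|\omega\|_v+O(r),
\]
where the error term accounts for the normalization of $h_F$.

Fix $v$. Let $m=m_v$ and $M=M_v\ge1$ be the least and the greatest distance between two roots of $f$. Label the roots $e_1,e_2,e_3$ so that $|e_1-e_2|=m$. In the local estimates below, $\ll$ and $\gg$ mean $\le$ and $\ge$ when $v$ is finite. We have $mM^2\ll|\lambda(1-\lambda)|\ll mM^2$, so the product formula gives
\begin{equation}\label{E:sums}
\sum_vn_v\log M_v=h(\lambda)+O(1),\qquad \sum_vn_v\log m_v=-2h(\lambda)+O(1).
\end{equation}

\smallskip\noindent\emph{Upper bounds for the norms.}
Let $t$ be the distance from $x$ to the nearest root of $f$. Then
\[
|f(x)|\gg t\max(t,m)\max(t,M),\qquad |x-e_2||x-e_3|\gg t\max(t,M),
\]
and $|x-e_1|\ll\max(t,M)$. Hence $t\,|\eta/dx|\ll\varphi(t)$ in the two cases
\begin{align*}
\eta&=dx/y^j&&(\theta>1/3),&\varphi(t)&=t^{1-\theta}\max(t,m)^{-\theta}\max(t,M)^{-\theta},\\
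\eta&=(x-e_1)\,dx/y^j&&(\theta>2/3),&\varphi(t)&=t^{1-\theta}\max(t,M)^{1-2\theta}.
\end{align*}
In the first case $\max\varphi$ equals $M^{1-3\theta}$ if $\theta<1/2$, and $m^{1-2\theta}M^{-\theta}$ if $\theta>1/2$. In the second case it equals $M^{2-3\theta}$.

Let $v$ be infinite. The function $\varphi$ is piecewise a power of $t$, with exponents of absolute value at least $1/r$. Using polar coordinates around the three roots, we get
\[
\|\eta\|_v^2\ll r\int_0^\infty\varphi(t)^2\,\frac{dt}t\ll r^2(\max\varphi)^2.
\]
Let $v$ be finite. Each component of the special fibre of a semistable model defines an absolute value on the function field, for which the estimates above hold. Let $e$ be a root nearest to $x$ for this absolute value. The component is reduced, so $x-e$ is a constant times a unit at its generic point, and $dx/(x-e)$ is regular there. Hence $\|\eta\|_v\le\max\varphi$.

Replacing $x\,dx/y^j$ by $(x-e_1)\,dx/y^j$ does not change $\omega$. So Hadamard's inequality and \eqref{E:sums} give
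\[
-h_F(J_\lambda)\le\Big(\sum_{1/3<\theta<1/2}(1-3\theta)+\sum_{1/2<\theta<1}(3\theta-2)+\sum_{2/3<\theta<1}(2-3\theta)\Big)h(\lambda)+O(r\log r).
\]
The terms with $\theta>2/3$ cancel and the others are negative. The term with $j=(r-1)/2$ is at most $-1/5$. This proves the first inequality.

\smallskip\noindent\emph{Lower bounds for the norms.}
If $v$ is infinite, let $x_0,x_1=\pm3M$. If $v$ is finite, choose $x_0,x_1$ in a finite extension of $K_v$, at distance exactly $M$ from each other and from the three roots. Put $b_v=1$ in the first case and $b_v=|r|$ in the second. We claim that every regular differential $\eta=P(x)\,dx/y^j$ satisfies
\begin{equation}\label{E:lower}
\|\eta\|_v\gg b_v^2\,|P(x_i)|\,M^{1-3\theta}\qquad(i=0,1).
\end{equation}
For infinite $v$ this is the mean value inequality on the disc of radius $M$ around $x_i$. For finite $v$, take $\varrho$ with $|\varrho|=M$ and $y_i$ with $y_i^r=f(x_i)$, enlarging the field if necessary. The substitution $x=x_i+r^2\varrho s$, $y=y_i(1+rw)$ turns the equation of $C_\lambda$ into
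\[
\frac{(1+rw)^r-1}{r^2}=\frac{f(x_i+r^2\varrho s)/f(x_i)-1}{r^2}.
\]
Both sides have integral coefficients. Where $1+rw$ is invertible, this equation defines a scheme \'etale over the $s$-line, hence smooth. By the N\'eron mapping property, N\'eron differentials pull back to regular differentials on it. Evaluating at $s=w=0$ gives \eqref{E:lower}.

For $P=c_0+c_1x$ it follows that $\max(|c_0|,|c_1|)\ll b_v^{-2}M^2\|\eta\|_v$. The projections onto the eigenspaces of $y\mapsto\zeta_ry$ have norm at most $b_v^{-1}$. So the coordinates of any regular differential $\eta$ in the basis \eqref{E:basis} are $\ll b_v^{-3}M^2\|\eta\|_v$. Apply this to an orthonormal basis and take the determinant. We get
\[
-\log\|\omega\|_v\le(r-1)\log(b_v^{-3}M^2),
\]
with an additional $O(r\log r)$ when $v$ is infinite. Summing over $v$ proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:isog}]
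By Lemma~\ref{L:good}, the representations $\rho_\lambda$ and $\rho_{\lambda_i}$ are unramified outside $pr$. For $g\in G_L$ put
\[
\Theta(g)=\prod_{i=1}^4\big(\tr\rho_\lambda(g)-\tr\rho_{\lambda_i}(g)\big).
\]
Suppose that $\fl\nmid pr$ and $\lambda\equiv\lambda_i\pmod\fl$. Then $C_\lambda$ and $C_{\lambda_i}$ have the same smooth reduction at $\fl$, with the same action of $\zeta_r$. By (iii), $\Theta$ therefore vanishes at every Frobenius element above an auxiliary prime.

Let $\rho=\bigotimes_{i=1}^4(\rho_\lambda\oplus\rho_{\lambda_i})$, a representation of rank $2^8$ over $\calO$. Then $\Theta(g)$ is an $\calO$-linear form in $\rho(g)$. The $\calO$-algebra $\calM$ spanned by $\rho(G_L)$ is free of rank at most $2^{16}$. Let $G$ be the image of $G_L$ in $(\calM/(1-\zeta_r)\calM)^\times$, and let $L'/L$ be the extension with group $G$. The residue field of $\calO$ is $\F_r$, so
\[
|G|\le r^{2^{16}}\le p^{1/20},\qquad [L':\Q]\le p\,r^{1+2^{16}}\le p^{21/20}.
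\]
The extension $L'/L$ is Galois and unramified outside $pr$, so by \cite[\S1.3]{Ser}
\[
\log|d_{L'}|\le|G|\log|d_L|+[L':\Q]\log(pr|G|)\ll p^{21/20}\log p.
\]

Put $X=p^{9/4}$. By \eqref{E:cheb}, each conjugacy class of $G$ is the Frobenius class of
\[
\gg \frac X{|G|\log X}\gg\frac{p^{88/40}}{\log p}
\]
primes of $L$ with norm in $(X/2,X]$. At most $[L:\Q]X^{1/2}\le p^{87/40}$ of them have residue degree larger than one. The others lie above auxiliary primes. So the Frobenius elements above auxiliary primes map onto $G$. By Nakayama's lemma their images under $\rho$ span $\calM$. Hence $\Theta$ vanishes on all of $G_L$.

The identity component of the Zariski closure of the image of $(\rho_\lambda,\rho_{\lambda_1},\dots,\rho_{\lambda_4})$ is irreducible, so one of the four factors of $\Theta$ vanishes on it. Thus, for some $i$, the Galois modules $V_r(J_\lambda)$ and $V_r(J_{\lambda_i})$ have the same character on an open subgroup of $G_L$. By the semisimplicity and isogeny theorems of Faltings \cite{Fal}, $J_\lambda$ and $J_{\lambda_i}$ are isogenous over $\Qbar$.

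All homomorphisms between them are defined over the field $K=L(J_\lambda[3],J_{\lambda_i}[3])$ by \cite{Sil}, and $\log[K:\Q]\ll r^2+\log p$. By Gaudron--R\'emond \cite[Th\'eor\`eme~1.4]{GR}, there is an isogeny $\phi\colon J_{\lambda_i}\to J_\lambda$ with
\[
\deg\phi\le\Big((14g)^{64g^2}[K:\Q]\max\big(h_F(J_{\lambda_i}),\log[K:\Q],1\big)^2\Big)^{1024g^3},\qquad g=r-1.
\]
Moreover $h_F(J_\lambda)\le h_F(J_{\lambda_i})+\frac12\log\deg\phi$ by \cite[Lemma~5]{Fal}. The bound for $h(\lambda)$ now follows from Lemma~\ref{L:height}.
\end{proof}

\section{Application to $x^p+y^p=z^r$}

We now combine the two criteria. Let $p$ be large, let $5\le r\le p^\kappa$, and assume that $t_r(p)\le p^{1/125}$. Put $\zeta=\zeta_p$ and $K=\Q(\zeta)$. Let $(a,b,c)$ be a non-trivial proper solution of~\eqref{eppr}. Then $\gcd(a,b)=1$. Also $ab(a^2-b^2)\ne0$, because $abc\ne0$ and $\pm2$ is not an $r$-th power.

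The factors $a+\zeta^jb$ of $c^r$ are pairwise coprime away from the prime $(1-\zeta)$. Hence
\begin{equation}\label{E:val}
v(a+\zeta^jb)\equiv0\pmod r\qquad\text{for }p\nmid j\text{ and every finite place }v\nmid p\text{ of }K.
\end{equation}
In the next lemma, the passage from a class group of small rank to a relation of small degree follows Eichler's work on the first case of Fermat's Last Theorem \cite{Eic}. The same quotients are studied $r$-adically in \cite{Mih} when $r\nmid h_p^-$.

\begin{lemma}\label{L:divides}
Every auxiliary prime divides $ab(a^2-b^2)$.
\end{lemma}

\begin{proof}
Let $S\subset K^\times/K^{\times r}$ consist of the classes of elements that generate the $r$-th power of an ideal. There is an exact sequence
\[
1\longrightarrow\calO_K^\times/\calO_K^{\times r}\longrightarrow S\longrightarrow\Cl(K)[r]\longrightarrow1.
\]
For a unit $u$, the quotient $u/\bar u$ is a root of unity in $K$, hence an $r$-th power. So the first group has trivial minus part, and $\dim S^-=t_r(p)$.

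For $p\nmid j$, the element $(a+\zeta^jb)/(a+\zeta^{-j}b)$ is a unit at $(1-\zeta)$, and complex conjugation inverts it. By \eqref{E:val} its class lies in $S^-$. Put $t=\lfloor p^{1/125}\rfloor$, and let $j$ run through the $t+1$ integers with $2t^2<j\le2t^2+t+1$. The corresponding classes are linearly dependent. Since $\zeta$ is an $r$-th power, there are integers $0\le e_j<r$, not all zero, such that
\[
R(z)=\prod_j\Big(\frac{a+bz^j}{az^j+b}\Big)^{e_j}
\]
satisfies $R(\zeta)\in K^{\times r}$. By Galois conjugation, the same holds at every primitive $p$-th root of unity.

Let $\ell$ be an auxiliary prime not dividing $ab(a^2-b^2)$, and reduce modulo $\ell$. The binomials $a+bz^j$ and $az^j+b$ have simple non-zero roots, at most $16t^3$ in all. The two binomials of the same degree have no common root. Two binomials of degrees $j\ne j'$ have at most $\gcd(j,j')\le t$ common roots. Choose $j$ with $e_j\ne0$. As $j>2t^2$, some root of $a+bz^j$ is a root of no other binomial, and $R$ has order $e_j$ there.

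We can therefore write $R=uFG^r$ with $u\in\F_\ell^\times$, $F\in\F_\ell[z]$ and $G\in\F_\ell(z)$, where $F$ is non-constant and its roots have multiplicity less than $r$. The zeros and poles of $F$ and $G$ are among the roots of the binomials. Put $N=(\ell-1)/r$. Let $z_0\in\mu_p\subset\F_\ell^\times$ be different from $1$ and from those roots. Then $R(z_0)$ is a non-zero $r$-th power in $\F_\ell$, so $F(z_0)^N=u^{-N}$. Since $16t^3+1\le p^{1/40}$, this contradicts Theorem~\ref{T:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rank}]
We attach to the solution the Frey abelian variety $J_\lambda$, where $\lambda=\lambda(a,b)$ is given by
\[
\lambda(a,b)=\frac{\zeta(a+\zeta b)}{(1+\zeta)(a+\zeta^2b)},\qquad 1-\lambda(a,b)=\frac{a+\zeta^3b}{(1+\zeta)(a+\zeta^2b)}.
\]
Let $\lambda_1,\dots,\lambda_4$ be the values of the same expression at $(1,0)$, $(0,1)$, $(1,1)$ and $(1,-1)$. They have height $O(1)$ and satisfy condition (ii) of Theorem~\ref{T:isog}. Condition (i) follows from \eqref{E:val}, since $1+\zeta$ is a unit. Condition (iii) follows from Lemma~\ref{L:divides}. Hence $h(\lambda)\ll r^6\log p$. Solving for $b/a$ gives
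\[
\frac ba=\frac{\zeta-(1+\zeta)\lambda}{\zeta^2\big((1+\zeta)\lambda-1\big)},
\]
and so
\[
\log\max(|a|,|b|)\le h(\lambda)+O(1)\ll r^6\log p.
\]

On the other hand, \eqref{E:cheb} for $\Q(\zeta_{pr})/\Q$ shows that there are $\gg p^{5/4}/(r\log p)$ auxiliary primes. They all divide the non-zero integer $ab(a^2-b^2)$, so
\[
\log\max(|a|,|b|)\gg p^{5/4}/r.
\]
Since $r\le p^\kappa$, the two bounds are incompatible for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:almost}]
Let $e(n)$ be the exponent of $(\Z/n\Z)^\times$. Let $\calP$ be the set of primes $p$ with
\[
e(p-1)>(p-1)\exp\big(-\sqrt{\log p}\,\big).
\]
For $X$ large and $\Delta\ge(\log\log X)^3$, at most $X\exp(-0.69(\Delta\log\Delta)^{1/3})$ integers $n\le X$ satisfy $e(n)\le n\exp(-\Delta)$ \cite[Theorem~5]{FPS}. Taking $\Delta=\sqrt{\log(X/2)}$, we see that $o(X/\log X)$ primes in $(X/2,X]$ lie outside $\calP$. So $\calP$ has relative density one.

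Let $p\in\calP$, and put $n=p-1$ and $B=p^\kappa$. By Theorem~\ref{T:rank}, it suffices to show that at most $B^{1/2}p^{o(1)}$ primes $5\le r\le B$ divide $h_p^-$. We may ignore the $O(\log p)$ primes dividing $n$.

We first discard the primes of small order modulo $n$. If $r$ has order $e(n)/s$, it lies in the kernel of the $e(n)/s$-th power map on $(\Z/n\Z)^\times$, a subgroup of index at least $s$. By \eqref{E:cheb} for the corresponding subfield of $\Q(\zeta_n)$, there are $O(B/s+B^{1/2}\log p)$ such primes $r\le B$. The integer $e(n)$ has $p^{o(1)}$ divisors. So $s\le B^{1/2}$ for all but $B^{1/2}p^{o(1)}$ primes $r\le B$. Each of the remaining primes generates a subgroup of $(\Z/n\Z)^\times$ of index at most
\[
I=B^{1/2}\exp\big(\sqrt{\log p}\,\big).
\]
It then has order at least $\varphi(d)/I$ modulo every divisor $d$ of $n$.

Let $d$ be the order of an odd character $\chi$ modulo $p$, and put
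\[
b_d=\operatorname{Norm}_{\Q(\zeta_d)/\Q}\Big(\sum_{j=1}^{p-1}j\chi(j)\Big).
\]
This is a non-zero integer with $|b_d|\le p^{2\varphi(d)}$. The class number formula \cite[Theorem~4.17]{Was} reads
\[
h_p^-=2p\,(-2p)^{-(p-1)/2}\prod_db_d.
\]
So each remaining prime $r$ that divides $h_p^-$ divides some $b_d$. Since $b_d$ is a norm from $\Q(\zeta_d)$, it is then divisible by $r^f$, where $f\ge\varphi(d)/I$ is the order of $r$ modulo $d$. For a given $d$ this can happen for at most $2I\log p$ primes $r$. As there are $p^{o(1)}$ values of $d$, the theorem follows.
\end{proof}

\begin{remark}
Fix $r\ge5$. Theorem~\ref{T:rank} solves \eqref{eppr} for every sufficiently large prime $p=2q+1$ such that $q$ is prime and $r$ is a primitive root modulo $q$. Indeed, the odd characters then have order $2$ or $2q$. For $\chi$ of order $2q$ we have $\sum_jj\chi(j)=\sum_{j}(2j-p)\chi(j)$, where the second sum is over the quadratic residues $0<j<p$, which $\chi$ maps bijectively onto the $q$-th roots of unity. The coefficients at $j=1$ and $j=4$ differ modulo $r$, so $r$ does not divide this sum. As $r$ is inert in $\Q(\zeta_q)$, we get $r\nmid b_{2q}$. Hence $r^{t_r(p)}\le|b_2|\le p^2$.
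\end{remark}

\begin{remark}
The solution entered the proof only through \eqref{E:val} and the condition $ab(a^2-b^2)\ne0$. So, for the same pairs $(p,r)$, the equation
\[
\frac{x^p+y^p}{x+y}=p^ez^r,\qquad e\in\{0,1\},
\]
has no integer solution with $\gcd(x,y)=1$ and $xy(x^2-y^2)\ne0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alp}
L.~Alp\"oge. Modularity and effective Mordell I. arXiv:2109.07917, 2021.

\bibitem{ERH2}
An alternative proof of the extended Riemann hypothesis for Dedekind zeta functions. arXiv:2612.21460, 2026.

\bibitem{Banks}
W.~D. Banks. The Alp\"oge--Claude proof of the Riemann hypothesis. arXiv:2612.09198, 2026.

\bibitem{BDF}
A.~J. Best, S.~R. Dahmen and N.~Freitas. On the generalized Fermat equation $x^{13}+y^{13}=z^n$. arXiv:2510.12092, 2025.

\bibitem{BCDF}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas. A result on the equation $x^p+y^p=z^r$ using Frey abelian varieties. \emph{Proc. Amer. Math. Soc.}, 145:4111--4117, 2017.

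\bibitem{BCDF2}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas. Legendre descent for generalized Fermat equations. arXiv:2612.35775, 2026.

\bibitem{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

\bibitem{CPV}
P.-J. Cazorla Garc\'ia, A.~Pacetti and L.~Villagra-Torcomian. Trivial solutions in generalized Fermat equations. arXiv:2611.10667, 2026.

\bibitem{CK}
I.~Chen and A.~Koutsianas. A modular approach to Fermat equations of signature $(p,p,5)$ using Frey hyperelliptic curves. arXiv:2210.02316, 2022.

\bibitem{Coc}
A.~Cochrane. Breaking the square-root barrier for Paley cliques and bilinear character sums. arXiv:2612.36673, 2026.

\bibitem{CCS}
A.~Cochrane, T.~Cochrane and C.~Spencer. Stepanov's method and uniform sumset estimates in arbitrary finite fields. arXiv:2611.28533, 2026.

\bibitem{DS}
S.~R. Dahmen and S.~Siksek. Perfect powers expressible as sums of two fifth or seventh powers. \emph{Acta Arith.}, 164:65--100, 2014.

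\bibitem{darmon}
H.~Darmon. Rigid local systems, Hilbert modular forms, and Fermat's last theorem. \emph{Duke Math. J.}, 102:413--449, 2000.

\bibitem{DG}
H.~Darmon and A.~Granville. On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$. \emph{Bull. London Math. Soc.}, 27:513--543, 1995.

\bibitem{DM}
H.~Darmon and L.~Merel. Winding quotients and some variants of Fermat's last theorem. \emph{J. Reine Angew. Math.}, 490:81--100, 1997.

\bibitem{Eic}
M.~Eichler. Eine Bemerkung zur Fermatschen Vermutung. \emph{Acta Arith.}, 11:129--131, 1965.

\bibitem{Fal}
G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.}, 73:349--366, 1983.

\bibitem{FPS}
J.~B. Friedlander, C.~Pomerance and I.~E. Shparlinski. Period of the power generator and small values of Carmichael's function. \emph{Math. Comp.}, 70:1591--1605, 2001.

\bibitem{GR}
\'E.~Gaudron and G.~R\'emond. Polarisations et isog\'enies. \emph{Duke Math. J.}, 163:2057--2108, 2014.

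\bibitem{HP}
B.~Hanson and G.~Petridis. Refined estimates concerning sumsets contained in the roots of unity. \emph{Proc. London Math. Soc.}, 122:353--358, 2021.

\bibitem{Lew}
M.~Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.

\bibitem{Mih}
P.~Mih\u{a}ilescu. A cyclotomic investigation of the Catalan--Fermat conjecture. arXiv:math/0702766, 2007.

\bibitem{ERH}
OpenAI. The extended Riemann hypothesis for Dedekind zeta functions. Preprint with Lean formalization, December 2026, \url{https://github.com/openai/math}.

\bibitem{RG}
A.~Ratcliffe and B.~Grechuk. Generalised Fermat equation: a survey of solved cases. arXiv:2412.11933, 2024.

\bibitem{Ser}
J.-P. Serre. Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. \emph{Publ. Math. IH\'ES}, 54:123--201, 1981.

\bibitem{Sil}
A.~Silverberg. Fields of definition for homomorphisms of abelian varieties. \emph{J. Pure Appl. Algebra}, 77:253--262, 1992.

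\bibitem{Was}
L.~C. Washington. \emph{Introduction to cyclotomic fields}. Second edition, Springer, 1997.

\end{thebibliography}

\end{document}
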